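# High-dimensional chaos in the Mackey–Glass equation with the classical rate constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Mackey–Glass equation with the classical ratio $\beta/\gamma=2$ is chaotic for every sufficiently large exponent $n$ and every sufficiently large delay $\tau$. The chaos has the scaling observed numerically by Farmer in 1982. The topological entropy stays between two positive constants as $\tau\to\infty$, and there is an ergodic measure whose dimension and number of positive Lyapunov exponents are both of order $\tau$. The proof needs no computer assistance.

## 1 Introduction

This paper proves the existence of chaos, of a dimension proportional to the delay, in the Mackey–Glass equation [15]

$$\dot x(t)=-\gamma x(t)+\beta\,\frac{x(t-\tau)}{1+x(t-\tau)^n}.\tag{1}$$

We rescale time so that $\gamma=1$. The rate constants used in [8, 15, 20] then correspond to $\beta=2$.

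Equation (1) is the standard example of a scalar equation with high-dimensional chaos. Farmer [8] found numerically that the dimension of the chaotic motion grows about linearly with $\tau$, while its entropy per unit time stays about constant.

Rigorous theory has lagged behind these experiments. For monotone feedback, Mallet-Paret and Sell [16] excluded chaos. An der Heiden and Walther [1], Lani-Wayda and Walther [13], and Lani-Wayda and Srzednicki [12] proved chaos for specially constructed nonlinearities. Lani-Wayda [11] constructed such a nonlinearity with a single hump.

For (1) itself, Szczelina and Zgliczyński [20] built a rigorous integrator, used it to obtain periodic orbits, and named a proof of chaos as the final aim of their programme. Further periodic orbits were validated in [14, 21], and transverse homoclinic orbits were computed numerically in [10]. Bartha, Krisztin and Vígh [3] and Benedek, Krisztin and Szczelina [4] obtained stable periodic orbits from the limit $n\to\infty$. The latter paper suggests this limit as a route to complicated dynamics. Chaos in (1) is listed as unproved in [4, 5].

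Our main results are Theorems 11 and 12. For $\beta$ equal or close to $2$, every $n\ge n_0$ and every $\tau\ge\tau_0$, they give symbolic dynamics and an ergodic measure $\mu$ such that

$$h_{\rm top}\asymp h_\mu\asymp1,\qquad \dim\mu\asymp\tau,\qquad \#\{\text{positive Lyapunov exponents}\}\asymp\tau,\qquad \text{largest exponent}\asymp\frac1\tau .$$

The implied constants do not depend on $\tau$. The substance lies in the lower bounds. A linear upper bound for the dimension of the attractor is known (see [2, Section 5.2]). The unstable manifold of the positive equilibrium gives a linear lower bound for that dimension, but says nothing about chaos.

We do not compute $n_0$ or $\tau_0$, so we make no claim for $n=9.65$ or $n=10$. Nor do we show that $\mu$ describes typical solutions.

The proof starts from a periodic solution of the limit equation of [3] which touches the discontinuity. Such a tangency is called grazing [18]. This solution reappears at arbitrarily large delays [24], and then one delay interval contains $N\asymp\tau$ tangencies. We regard these as the sites of a lattice, in the spirit of [9]. Near a tangency a solution can have two different pasts with the same future, as at a snap-back repeller [17]. This gives of order $N$ binary choices in a bounded number of delay intervals.

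The main difficulty is that every choice shifts the local phase of the oscillation, and the phase has no restoring force that is uniform in $N$. We spend a fixed proportion of the choices on cancelling this drift. Turaev and Zelik [23] controlled a drift by a choice of symbols for Ginzburg–Landau equations. The rule we use is first-order sigma-delta quantization [7].

Section 2 constructs the grazing orbit. Section 3 describes nearby solutions by a difference equation, and Section 4 solves it backward in time. Section 5 passes to finite $n$. Section 6 states and proves the main theorems.

### 1.1 Notation

We write $x_t(s)=x(t+s)$ for $s\in[-\tau,0]$. For vectors and sequences, $|\cdot|$ is the supremum norm. The letters $c,C$ denote positive constants that may change from line to line. They never depend on $\tau$, on $N$, or on the data and symbols under consideration. The word *uniformly* has the same meaning.

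A map is *$\eta$-close* to a linear operator if their difference has Lipschitz constant at most $\eta$.

### 1.2 Basic properties and quoted results

Let $1\le\beta\le3$, $n\ge2$ and $f(x)=\beta x/(1+x^n)$. Equation (1) defines a semiflow $\varphi_t$ on $C([-\tau,0],[0,\infty))$. Its global attractor $\mathcal A$ consists of the segments of bounded solutions defined on $\mathbb R$. It is compact and $\varphi_t\mathcal A=\mathcal A$. Entropies and Lyapunov exponents are taken per unit time unless a map is specified.

We use the variational principle for entropy and the following results.

* **Analyticity** [19]. A solution of (1) on $\mathbb R$ with values in a compact subset of $(0,\infty)$ is real analytic.
* **Local entropy** [6]. Let $\mu$ be ergodic, with entropy $0<h<\infty$, for a continuous map of a compact metric space. Then the Bowen balls satisfy $\lim_{\rho\to0}\liminf_{j\to\infty}-\frac1j\log\mu(B_j(x,\rho))=h$ almost everywhere.
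* **Oseledets' theorem and Ruelle's inequality** [22]. Let a $C^1$ map of an open subset of a Banach space be a homeomorphism of a compact set, with compact injective derivatives there. For an ergodic measure on this set, the finite Lyapunov exponents have finite-dimensional Oseledets spaces. The entropy is at most the sum of the positive exponents, counted with multiplicity.

## 2 A grazing periodic orbit of the limit equation

For $\beta=2$ and $n=\infty$, equation (1) becomes

$$\dot x(t)=-x(t)+2x(t-\tau)\,\mathbf 1[x(t-\tau)<1].\tag{2}$$

Its solutions are locally Lipschitz and satisfy (2) almost everywhere.

### 2.1 The orbit

Put $p_l(s)=(2s)^le^{-s}/l!$ for $s\ge0$, put $p_l(s)=0$ for $s<0$, and let $p_{-1}=0$. Then $p_{l+1}'+p_{l+1}=2p_l$. For $\sigma>0$ define

$$X(s)=\sum_{l=0}^3p_l(s-l\sigma),\qquad 0\le s\le4\sigma .$$

Thus $X'(s)=-X(s)+2X(s-\sigma)$ for $s>\sigma$.

**Lemma 1.** There are $\sigma\in[2.58,2.59]$, $g\in[0.36,0.38]$ and $u\in[1.11,1.12]$ such that, with $U=2\sigma+u$ and $G=3\sigma+g$:

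1. $0<X<1$ on $(0,U)$, $X(U)=1$, and $X'(U)\in[0.5106,0.5132]$;
2. $1<X<2$ on $(U,U+\sigma]\setminus\{G\}$, $X(G)=1$, and $X'(G)=0<X''(G)$;
3. $P:=X(U+\sigma)\in[1.301,1.312]$.

**Proof.** For $0\le s\le\sigma$ write $X_j(s)=X(j\sigma+s)$. Then

$$\begin{aligned}
X_1(s)&=e^{-s}\big(2s+e^{-\sigma}\big),\\
X_2(s)&=e^{-s}\big(2s^2+2(\sigma+s)e^{-\sigma}+e^{-2\sigma}\big),\\
X_3(s)&=e^{-s}\big(\tfrac43s^3+2(\sigma+s)^2e^{-\sigma}+2(2\sigma+s)e^{-2\sigma}+e^{-3\sigma}\big).
\end{aligned}$$

These expressions decrease in $\sigma$ for $\sigma>2$. Substitution gives the following values, to within $10^{-5}$.

| | $\sigma=2.58$ | $\sigma=2.59$ |
|---|---|---|
| $X_2(0.36),\ X_2(0.38)$ | 0.49569, 0.50819 | 0.49357, 0.50609 |
| $X_3(0),\ X_3(0.37)$ | 1.06845, 1.00179 | 1.06521, 0.99813 |
| $X_1(1.11),\ X_1(1.12)$ | 0.75659, 0.75559 | 0.75634, 0.75534 |
| $X_2(1.11),\ X_2(1.12)$ | 0.99828, 1.00340 | 0.99691, 1.00203 |
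| $X_3(1.11),\ X_3(1.12)$ | 1.30487, 1.31180 | 1.30136, 1.30830 |

On $[0.36,0.38]$ we have $X_1>1/2$ and $X_2<1$, so $X_2'=2X_1-X_2>0$. Hence $X_2=1/2$ at exactly one point $g(\sigma)$ of this interval, and $g$ is continuous in $\sigma$.

On the same interval, $|(e^s(X_3-1))'|=e^s|2X_2-1|<0.03$. Therefore $X_3(g)-1$ has the sign of $X_3(0.37)-1$ for both $\sigma=2.58$ and $\sigma=2.59$. These signs differ, so we can choose $\sigma$ with $X_3(g)=1$. Then $X'(G)=2X_2(g)-1=0$ and $X''(G)=2X_2'(g)>0$.

The table gives $u\in[1.11,1.12]$ with $X_2(u)=1$. On this interval $X_1$ decreases. Also $X_3$ increases there, because $X_2>0.9$ and $X_3<1.4$. This yields the bounds for $X'(U)=2X_1(u)-1$ and for $P$.

It remains to exclude other solutions of $X=1$. On $(0,\sigma]$ we have $X=e^{-s}<1$, and $X_1\le2/e+e^{-\sigma}<1$.

Extend $e^s(X_2-1)$ to $\mathbb R$ by its formula. By Rolle's theorem it has at most three zeros, counted with multiplicity. Its signs at $-\infty,0,\sigma,+\infty$ are $+,-,+,-$. So $u$ is its only zero in $[0,\sigma]$.

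Similarly $e^s(X_3-1)$ has at most four zeros. It is negative near $\pm\infty$ and positive at $0$ and $u$. So the double zero $g$ is its only zero in $[0,u]$.

Finally, $X'\le2-X$ on $[0,U+\sigma]$ gives $X<2$. ∎

Fix these numbers and set

$$T=U+\sigma+\log P,\qquad \theta=G+\sigma-T,\qquad \alpha=2/X'(U).$$

Then $\log P\in[0.263,0.272]$, $T\in[9.11,9.17]$, $\theta\in[1.548,1.597]$ and $\alpha\in[3.897,3.917]$.

Let $X_*$ be the $T$-periodic function equal to $X$ on $[0,U+\sigma]$ and to $e^{T-s}$ on $[U+\sigma,T]$. It solves (2) for $\tau=\sigma$, and hence for $\tau=\sigma+NT$ with any $N\in\mathbb N$. It crosses the level $1$ at $0$ and $U$, and touches it from above at $G$.

The enclosures show that, modulo $T$, the points $0,U,G$ are at distance more than $0.2$ from each other and from

$$\sigma,\ \ U+\sigma,\ \ \theta,\qquad 2\sigma,\ \ U+2\sigma,\ \ \theta+\sigma,\qquad 3\sigma,\ \ \theta+2\sigma.\tag{3}$$

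They also give $\theta+3\sigma>U+\sigma+0.4$.

### 2.2 Coefficients of the linearization

For $0\le l\le3$ in the first line and $0\le l\le2$ in the second, define

$$\begin{aligned}
m_l&=P^{-1}(\alpha p_{l-1}'-p_l')(U+\sigma-l\sigma),& c_l&=p_l'(G-l\sigma),\\
a_l&=P^{-1}(p_l-\alpha p_{l-1})(U+\sigma-\theta-l\sigma),& q_l&=p_l(G-\theta-l\sigma).
\end{aligned}$$

**Lemma 2.** We have $\sum m_l=1$, $\sum c_l=0$, and

$$\begin{gathered}
0<m_0<0.0002,\quad 0<m_1<0.01,\quad -0.17<m_2<-0.154,\quad 1.14<m_3<1.17,\\
0<a_0<0.001,\quad 0<a_1<0.04,\quad -0.74<a_2<-0.64,\\
c_0,c_1,c_2<0,\quad 0.3<c_3<0.36,\quad |c_1|+2|c_0|<c_3/5,\qquad q_0,q_1>0,\quad q_2>0.9 .
\end{gathered}$$

**Proof.** The two sums equal $P^{-1}(\alpha X'(U)-X'(U+\sigma))=1$ and $X'(G)=0$. Next, $m_0=e^{-T}$, $a_0=e^{\theta-T}$, $c_0=-e^{-G}$, and $c_2=p_2'(\sigma+g)<0$. The other quantities are listed below.

| quantity | formula | argument $s$ |
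|---|---|---|
| $Pm_1$ | $e^{-s}(2s-2-\alpha)$ | $U\in[6.27,6.30]$ |
| $Pm_2$ | $-2e^{-s}(\alpha(s-1)-s(s-2))$ | $\sigma+u\in[3.69,3.71]$ |
| $Pa_1$ | $e^{-s}(2s-\alpha)$ | $\sigma+2u-g+\log P\in[4.683,4.742]$ |
| $Pa_2$ | $-2se^{-s}(\alpha-s)$ | $2u-g+\log P\in[2.103,2.152]$ |
| $c_1$ | $2(1-s)e^{-s}$ | $2\sigma+g\in[5.52,5.56]$ |
| $c_3$ | $s^2(4-\frac43s)e^{-s}$ | $g\in[0.36,0.38]$ |
| $q_2$ | $2s^2e^{-s}$ | $u+\log P\in[1.373,1.392]$ |

Bounding each factor separately gives the stated inequalities. For $m_2$, for example, $e^{-s}\in[0.024477,0.024973]$ and the bracket lies in $[4.138,4.380]$. Hence $|m_2|\in[0.1543,0.1683]$. The bounds for $m_3$ follow from $\sum m_l=1$. ∎

We put $\bar m=\sum l\,m_l\in(3.13,3.17)$ and $h_*=\sum l\,c_l=-c_2-2c_1-3c_0>0$.

## 3 Finite representation of nearby solutions

### 3.1 Cells and gaps

Write the delay as

$$\tau=N\tilde T+\tilde\sigma,\qquad \tilde T=T+\nu,\qquad\tilde\sigma=\sigma-\varepsilon,$$

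with $\varepsilon$ and $\nu$ small. The $k$-th oscillation of a solution is called *cell $k$*, and $s=t-k\tilde T$ is its local time. In cell $k$ the solution crosses $1$ downward at a small local time $d_k$.

For $k$ in a set $\mathcal J$, the solution also dips below $1$ near $G$, on an interval $J_k=[\zeta_k-\kappa_k/4,\ \zeta_k+\kappa_k/4]$. We call this interval a *gap*. For $k\notin\mathcal J$ we put $\kappa_k=0$ and $J_k=\emptyset$. The set $\mathcal J$ always has diameter less than $N$.

Define

$$\begin{aligned}
Y_k(s)={}&e^{d_k-s}+\sum_{l=1}^3p_l(s-l\tilde\sigma-d_{k-lN})\\
&+\sum_{l=0}^2\int_{J_{k-(l+1)N-1}}2Y_{k-(l+1)N-1}(s')\,p_l\big(s-s'+\tilde T-(l+1)\tilde\sigma\big)\,ds'.
\end{aligned}\tag{4}$$

The definition is not circular, since $Y_k$ has no integral terms when $k\in\mathcal J$. For such $k$, define $\zeta_k$ near $G$ by $\int_{-1}^1Y_k'(\zeta_k+t\kappa_k/4)\,dt=0$. This is possible because $X''(G)>0$, and it makes $Y_k$ take equal values at the two ends of $J_k$. Integrals over $J_k$ are oriented, so that $\kappa_k$ may have either sign for now.

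Let $U_k$ be the solution of $Y_k=1$ near $U$, and put $S_k=U_{k-N}+\tilde\sigma$. We impose the equations

$$\tilde T+d_{k+1}=S_k+\log Y_k(S_k),\tag{5}$$

$$Y_k(\zeta_k+\kappa_k/4)=1\qquad(k\in\mathcal J).\tag{6}$$

The functions (4) are smooth in all variables for $s$ near $U$, $G$ and $U+\sigma$. So each equation is smooth, involves a bounded number of variables, and has one of finitely many forms. All equations hold when $d,\kappa,\varepsilon,\nu$ vanish.

**Lemma 3.** Let $d,\kappa,\varepsilon,\nu$ be small and satisfy (5) and (6) on a range of consecutive cells. Assume there that $\kappa_k>0$ for $k\in\mathcal J$, and that $Y_k>1$ near $G$ for $k\notin\mathcal J$. Then

$$x(k\tilde T+s)=Y_k(s),\qquad S_{k-1}-\tilde T\le s\le S_k,\tag{7}$$

is continuous, and solves (2) wherever $t$ and $t-\tau$ both lie in this range.

**Proof.** Equation (5) says that consecutive pieces agree at their common endpoint.

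As $t$ runs through cell $k$, the time $t-\tau$ runs from the upward crossing $U_{k-N-1}$ of cell $k-N-1$ to the upward crossing $U_{k-N}$ of cell $k-N$. By Lemma 1, on this stretch $x<1$ exactly in the interior of $J_{k-N-1}$ and on $(d_{k-N},U_{k-N})$. So (2) reads

$$Y_k'+Y_k=2Y_{k-N}(s-\tilde\sigma)\mathbf 1[s>\tilde\sigma+d_{k-N}]+2(Y_{k-N-1}\mathbf 1_{J_{k-N-1}})(s+\tilde T-\tilde\sigma).\tag{8}$$

This follows from (4) and $p_{l+1}'+p_{l+1}=2p_l$. Two terms on the right have no counterpart on the left. They start near $4\sigma$ and $\theta+3\sigma$, and therefore vanish for $s\le S_k$. ∎

### 3.2 Linearization

To first order in $d,\kappa,\varepsilon,\nu$, the difference $Y_k-X$ near $U$, $G$ and $U+\sigma$ is

$$\delta Y_k(s)=-\sum_{l=0}^3p_l'(s-l\sigma)(d_{k-lN}-l\varepsilon)+\sum_{l=0}^2p_l(s-\theta-l\sigma)\kappa_{k-(l+1)N-1}.$$

We have $\delta S_k=-\delta Y_{k-N}(U)/X'(U)-\varepsilon$. The derivative of $s+\log X(s)$ at $U+\sigma$ is $2/P$. So the variation of the right side of (5) is $P^{-1}\big(\delta Y_k(U+\sigma)-\alpha\,\delta Y_{k-N}(U)-2\varepsilon\big)$. The linear part of (5) is therefore

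$$\nu+\bar m\varepsilon+d_{k+1}=\sum_{l=0}^3m_ld_{k-lN}+\sum_{l=0}^2a_l\kappa_{k-(l+1)N-1}.\tag{9}$$

Since $X'(G)=0$, the minimum of $Y_k-1$ near $G$ equals, up to second order terms,

$$\delta Y_k(G)=h_*\varepsilon-\sum_{l=0}^3c_ld_{k-lN}+\sum_{l=0}^2q_l\kappa_{k-(l+1)N-1}.\tag{10}$$

For the same reason, the linear part of (6) is $\delta Y_k(G)=0$.

## 4 Solving the limit equation backward in time

Reverse the index and rescale by putting $y_r=d_{-r}/\varepsilon$ and $\xi_r=\kappa_{-r}/\varepsilon$. Let $w$ and $z$ act on sequences by $(wy)_r=y_{r-N}$ and $(zy)_r=y_{r-1}$. Formal power series in $w,z$ then act on sequences that vanish for $r<0$. Define

$$M=\sum m_lw^{3-l},\quad A=-\sum a_lw^{2-l},\quad H=\sum c_lw^{3-l},\quad Q=\sum q_lw^{2-l},\quad \Delta=M-zw^3 .$$

In this notation (9) reads $\Delta y=\nu/\varepsilon+\bar m+z^{-1}A\xi$. The quantity (10), divided by $\varepsilon$, is

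$$h=h_*-w^{-3}Hy+w^{-3}z^{-1}Q\xi.\tag{11}$$

For complex $|w|\le1$ we have $\operatorname{Re}(1-w^j)\le j^2\operatorname{Re}(1-w)$. Indeed, this holds on the unit circle and both sides are harmonic. Since $M(1)=1$ and $|m_2|-4m_1-9m_0>0.1$, it follows that

$$\operatorname{Re}M(w)\ge1+\tfrac1{10}\operatorname{Re}(1-w)\qquad(|w|\le1).\tag{12}$$

### 4.1 The effect of one gap

When the future is held fixed, the gaps contribute $-w^{-3}z^{-1}B\xi$ to $h$, where

$$B=\frac{HA}{\Delta}-Q=\sum_{0\le 3i\le j}B_{j,i}\,w^jz^i .$$

The next lemma says that a gap lowers the minimum in its own cell by more than it lowers any other minimum.

**Lemma 4.** We have $B_{3,1}=\Gamma:=c_3|a_2|/m_3^2>0$. Every other coefficient of $B$ is at most $0.99\,\Gamma$.

**Proof.** Let $\|\cdot\|_1$ denote the sum of the moduli of the coefficients. The polynomial $(1+0.07w)M$ equals $1.07$ at $w=1$. By Lemma 2, its coefficients of $w$ and $w^2$ are negative. Those of $w^3$ and $w^4$ are positive, with sum below $0.001$. So its constant term exceeds the sum of the moduli of the other coefficients by at least $1.068$. A Neumann series gives

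$$\|1/M\|_1\le1.07/1.068<1.002 .$$

Also $\|A\|_1\le1.07|a_2|$.

Expanding $1/\Delta$ in $z$ gives

$$B=c_3|a_2|\sum_{i\ge0}z^iw^{3i}b_i(w)-Q,\qquad b_i=\frac{H}{c_3}\cdot\frac{A}{|a_2|M^{i+1}}.$$

The constant term of $b_i$ is $m_3^{-i-1}$. This gives $B_{3,1}=\Gamma$ and $B_{0,0}=c_3|a_2|/m_3-q_2<0$. The coefficients of $Q$ are positive and $m_3^{-2}>0.73$. So it suffices to bound all remaining coefficients of the $b_i$ from above by $0.72$.

*Case $i\le2$.* Write $H/c_3=1-H_1$, where $H_1$ has no constant term and has nonnegative coefficients with sum $1$. The second factor of $b_i$ is $m_3^{-i-1}+A_i$, where $A_i$ has no constant term and

$$\|A_i\|_1\le1.07\cdot1.002^{3}-1.17^{-3}<0.46 .$$

Hence the nonconstant coefficients of $b_i$ are at most $0.46$. In particular, all coefficients of $b_2$ are at most $1.14^{-3}<0.675$. Their moduli are at most $1.08$.

*Case $3\le i\le18$.* The coefficients of $M^{2-i}$ have sum $1$, and $\|M^{2-i}\|_1\le1.002^{16}<1.04$. Thus the positive ones sum to at most $1.02$ and the negative ones to at least $-0.02$. The coefficients of $b_i=M^{2-i}b_2$ are at most $1.02\cdot0.675+0.02\cdot1.08<0.72$.

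*Case $i\ge19$.* On the unit circle, Lemma 2 gives $|H|\le1.2\,c_3|1-w|$. By (12),

$$|M|^{i+1}\ge\big(1+|1-w|^2/20\big)^{20}\ge1+|1-w|^2\ge2|1-w| .$$

So $|b_i|\le1.2\cdot1.07/2<0.72$ on the circle, and this bounds the coefficients. ∎

### 4.2 Decay of perturbations

**Lemma 5.** Let $R$ be one of $1-w$, $1-z$, $H$.

1. The coefficient of $w^j$ in $R/\Delta$ is a polynomial in $z$ with $\|\cdot\|_1\le C(1+j)^{-1/4}$. The coefficient of $w^jz^i$ in $1/\Delta$ has modulus at most $C(1+j)^{-1/2}$.
2. If $F$ is supported in $[0,12N)$ and $0\le r\le N^2$, then $|((R/\Delta)F)_r|\le C|F|(1+r/N)^{-1/4}$. If $F$ is supported at a single point, this holds for $R=1$ as well.

**Proof.** Put $z=e^{\mathrm i\vartheta}$ with $|\vartheta|\le\pi$. By (12), $\Delta$ has no zero with $|w|\le1$, except for $w=1$ when $\vartheta=0$. This zero is simple, since $\partial_w\Delta(1,1)=-\bar m$. It continues to a zero $w(\vartheta)$ for small $\vartheta$, with $w'(0)\ne0$.

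Write $w(\vartheta)=(1+t)e^{\mathrm i\vartheta'}$, where $t\ge0$. By (12),

$$Ct\ge|\Delta(e^{\mathrm i\vartheta'},z)|\ge(1-\cos\vartheta')/10 .$$

Also $|\vartheta|\le C(|\vartheta'|+t)$. Together these give $t\ge c\vartheta^2$.

Now move the contour in Cauchy's formula slightly outside the unit circle. For small $\vartheta$ this picks up the residue at $w(\vartheta)$. The coefficient of $w^j$ in $1/\Delta$ is therefore $O(e^{-cj\vartheta^2})$. Since $R$ vanishes at $w=z=1$, the coefficient of $w^j$ in $R/\Delta$ is $O(|\vartheta|e^{-cj\vartheta^2}+e^{-cj})$.

The first bound has integral $O(j^{-1/2})$, and the second has $L^2$ norm $O(j^{-3/4})$. The coefficient of $w^j$ has degree at most $j/3+1$ in $z$. Parseval's identity and the Cauchy–Schwarz inequality give part 1.

In part 2, a term $w^jz^i$ can contribute only if $j\le N$, and then $i\le N$. So only values of $j$ in $[r/N-13,\ r/N]$ contribute, and part 1 applies. ∎

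### 4.3 Choosing the gaps

Let $\ell,L$ be large integers, let $v>0$, and put $K=\lfloor N/(3\ell)\rfloor-1$. The numbers $8N+j\ell$ with $1\le j\le3K$ are called *sites*. Given a set $J$ of sites and data $y_0,\dots,y_{3N}$, consider the linear system

$$\begin{gathered}
(\Delta y)_r=-\frac vL\Big(\bar m+\frac1N\Big)+(z^{-1}A\xi)_r\qquad(3N<r\le(L+6)N),\\
h_r=0\quad(r\in J),\qquad \xi_r=0\quad(r\notin J),
\end{gathered}\tag{13}$$

with $h$ given by (11).

**Proposition 6.** One can fix $\ell,v,L$ so that the following holds for all large $N$. System (13) is uniquely solvable, and its inverse is uniformly bounded in the supremum norm. For all data with $|y_r|\le v/100$ and every $\omega\in\{0,1\}^K$, there is a set $J$ of sites such that:

1. $8N+(3i-2)\ell\in J$ if and only if $\omega_i=1$;
2. $\xi_r\ge c$ for $r\in J$, and $h_r\ge c$ for all other $r\in[1,(L+3)N]$;
3. $|y_r|\le v/200$ for $LN\le r\le(L+3)N$.

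**Proof.** Put $E=A(1)h_*/\Gamma>0$ and $v=E/(7\ell)$. Assume $L\ge300$ and $N\ge L+7$.

*Step 1. Removing the constant term.* Write $y_r=\hat y_r+v(1-r/(LN))$ for $r\ge0$, and put $\hat y_r=0$ for $r<0$. The operator $\Delta$ maps the sequence $r/N$ to the constant $\bar m+1/N$. Hence

$$\Delta\hat y=F:=F^0+z^{-1}A\xi,$$

where $F^0$ is determined by the data, is supported in $[0,3N]$, and satisfies $|F^0|\le Cv$.

For a sequence $F$ put $\bar F_i=\sum_jF_{i+jN}$ for $0\le i<N$, and $\bar F_i=0$ otherwise. On $[0,3N]$ we have $|\hat y_r+v|\le v/50$. For $1\le i<N$ this gives $|\bar F^0_i+\bar mv|\le(3m_3+2|m_2|+m_1)v/50$. Therefore

$$-4v\le\bar F^0_i\le-3v\qquad(1\le i<N).\tag{14}$$

Substituting into (11) gives

$$h=h^0-w^{-3}z^{-1}B\xi,$$

where $h^0$ does not depend on $J$. By Lemma 5 and $H(1)=0$, we have $|h^0-h_*|\le Cv$, with $C$ independent of $\ell$ and $L$. Take $\ell$ so large that $|h^0-h_*|\le0.001h_*$.

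*Step 2. The sizes of the gaps.* In the formula for $h$, the term $B_{j,i}$ shifts the index by $(j-3)N+i-1$. Since $0\le3i\le j$, this shift is a difference of two sites only for $(j,i)=(3,1)$. Thus the equations $h_r=0$ decouple, and

$$\xi_r=h^0_r/\Gamma\in[0.999,1.001]\cdot h_*/\Gamma\qquad(r\in J).$$

The same elimination solves (13) with arbitrary bounded right-hand sides. It uses only powers $w^j$ with $j\le L+6$. So the inverse is bounded independently of $N$ and $J$.

*Step 3. No other gap opens.* Let $r\notin J$. As in Lemma 5, at most $14$ values of $j$ contribute to $(w^{-3}z^{-1}B\xi)_r$. By that lemma there is $j_0$, independent of $\ell$ and $L$, such that the terms with $j>j_0$ contribute at most $0.001\,\Gamma|\xi|$.

Take $\ell>j_0$. A nonzero term with $j\le j_0$ has $0\le i<\ell$. Its site and its index $i$ are then determined by $r$ modulo $N$, and these determine $j$. So there is at most one such term. It is not the term $B_{3,1}$, because $r\notin J$. Lemma 4 gives

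$$h_r\ge(0.999-0.991\cdot1.001)h_*>0.007h_* .$$

Assertion 2 therefore holds for every $J$. The numbers $\ell$ and $v$ are now fixed.

*Step 4. Cancelling the drift.* We have $\bar F_i=\bar F_i^0+A(1)\xi_{8N+i+1}$. Divide the indices $0\le i<3K\ell$ into $K$ consecutive groups of length $3\ell$. Each group corresponds to three sites.

By (14), the sum of $\bar F^0$ over each group after the first lies in $[-12E/7,-9E/7]$. Each site included in $J$ adds between $0.999E$ and $1.001E$.

Treat the groups in order. Include the first site of a group as prescribed by $\omega$. Include both of the other two sites if the sum of $\bar F$ over the preceding groups is negative, and include neither otherwise. From the second group on, the running sum increases when it is negative and decreases otherwise. Its increments are bounded, and fewer than $6\ell$ indices remain after the last group. So the partial sums $\Sigma_i=\bar F_0+\dots+\bar F_i$, for $0\le i<N$, are bounded independently of $L$ and $N$.

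Extend $\Sigma$ by zero. Then

$$F=(1-w)F'+(1-z)\Sigma+\Sigma_{N-1}\mathbf 1_{\{N\}},$$

where $F'=(F-\bar F)/(1-w)$ is uniformly bounded and supported in $[0,12N)$. Lemma 5 gives $|\hat y_r|\le CL^{-1/4}$ for $LN\le r\le(L+3)N$, with $C$ independent of $L$. In this range $|y_r-\hat y_r|\le3v/L$. Assertion 3 follows once $L$ is large. ∎

### 4.4 One block of the limit equation

Let $\varepsilon>0$ be small. For a given large $\tau$ put

$$\nu_*=-\varepsilon\bar m(1+v/L),\qquad N=\Big\lfloor\frac{\tau-\tilde\sigma}{T+\nu_*}\Big\rfloor,\qquad\tilde T=\frac{\tau-\tilde\sigma}N .$$

Choose $\tau_0$ so that, for $\tau\ge\tau_0$, Proposition 6 applies and $N\ge\varepsilon^{-2}$. Then $\nu=\nu_*+O(\varepsilon^2)$. Set

$$\Theta=LN\tilde T,\qquad I=[-3N\tilde T-\tfrac1{10},\ 1],\qquad \hat I=[-\Theta-3N\tilde T-\tfrac1{10},\ 1].$$

Let $d=(d_k)_{-3N\le k\le0}$ be small. In the absence of gaps, (5) involves only $d_{k+1},d_k,d_{k-N},d_{k-2N},d_{k-3N}$. Since $m_3\neq0$, it has a unique small solution $d_{k-3N}$. Solving it for $-3N\le k\le-1$ determines $d_k$ for $k\ge-6N$. Formula (7) then defines a function $\iota(d)$ on $I$.

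Put $\pi(x)=(\log x(k\tilde T))_{-3N\le k\le0}$, so that $\pi(\iota(d))=d$. Let $\mathcal D=\{|d|\le\varepsilon v/100\}$.

Fix $\rho<0.05$ so that $X_*'\ne0$ within distance $\rho$ of $0$ and $U$, and $X_*''>0$ within distance $\rho$ of $G$. Let $V$ be the closed $\rho$-neighbourhood of $\{0,U,G\}+\tilde T\mathbb Z$. By (3),

$$V\cap(V+\tau)=V\cap(V+2\tau)=\emptyset,\qquad 1\notin V\cup(V+\tau).\tag{15}$$

To read the symbols from a solution, put

$$D(x,t)=e\,x(t+1)-x(t),\qquad t_i=1-\big(7N+(3i-2)\ell-1\big)\tilde T\quad(1\le i\le K).$$

**Proposition 7.** One can fix $\varepsilon>0$, and then $\delta>0$, with the following property. Let $\tau\ge\tau_0$, $d\in\mathcal D$ and $\omega\in\{0,1\}^K$. There are a uniformly Lipschitz map $\Psi$ on $\{|d'-d|\le\varepsilon^2\}$ and functions $x^{d'}$ on $\hat I$, solving (2) for $t\ge1-\Theta$, such that

$$x^{d'}|_I=\iota(d'),\qquad x^{d'}(\cdot-\Theta)|_I=\iota(\Psi(d')),\qquad|\Psi(d)|\le\varepsilon v/150 .$$

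The function $x^0:=x^d$ has these further properties.

1. It is $3$-Lipschitz and $2\delta\le x^0\le2-\delta$. Outside the interior of $V$, $|x^0-1|\ge\delta$. On $V$ it is $C^2$, with $|\ddot x^0|\le C$ and $|x^0-1|+|\dot x^0|\ge\delta$.
2. $D(x^0,t_i)\ge3\delta$ if $\omega_i=1$, and $D(x^0,t_i)=0$ if $\omega_i=0$.

**Proof.** Take $J$ from Proposition 6 for the data $y_r=d_{-r}/\varepsilon$, and put $\mathcal J=-J$. Consider (5) for $-(L+3)N\le k\le-1$, together with (6), with data $d'$. The unknowns are $d_k$ for $-(L+6)N\le k<-3N$ and $\kappa_k$ for $k\in\mathcal J$.

This system has uniformly bounded second derivatives in the supremum norm. Its linear part is $\varepsilon$ times (13), up to $O(\varepsilon^2)$ in the data and the constant term. That linear part has a uniformly bounded inverse. The implicit function theorem gives a solution which is uniformly Lipschitz in $d'$ and satisfies

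$$d_{-r}=\varepsilon y_r+O(\varepsilon^2),\qquad\kappa_{-r}=\varepsilon\xi_r+O(\varepsilon^2).$$

For small $\varepsilon$ we obtain $\kappa_k\ge c\varepsilon$ on $\mathcal J$. In the other cells $Y_k\ge1+c\varepsilon$ near $G$. Lemma 3 now gives $x^{d'}$.

Put $\Psi(d')=(d_{k-LN})_{-3N\le k\le0}$. No gap enters the formulas on $I$ or on $I-\Theta$, which proves the two identities. The bound for $\Psi(d)$ follows from assertion 3 of Proposition 6.

Property 1 follows from Lemma 1, except near $G$. There $Y_k$ is uniformly convex. Its minimum is at least $1+c\varepsilon$ if $k\notin\mathcal J$, and at most $1-c\varepsilon^2$ if $k\in\mathcal J$. This gives property 1 with $\delta$ depending on $\varepsilon$.

Finally, let $k=-8N-(3i-2)\ell$. Then $t_i$ is local time $1$ in cell $k+N+1$. Since $1<\theta<2<\sigma$, formula (4) gives $D(x^0,t_i)=\kappa_ke^{\theta-1}(1+O(\varepsilon))$. This is property 2. ∎

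From now on $\varepsilon$, $\delta$ and $\tau_0$ are fixed, and constants may depend on them.

## 5 Passing to finite exponents

### 5.1 Convergence of the solution operators

Solutions of (2) near $x^0$ have corners in $V+\tau$. We use a norm that is weak there:

$$\|y\|=\sup_t\int_t^{t+1}|y|+\sup_{t\notin V+\tau}|y(t)|+\sup_{t\in V}|\dot y(t)| .$$

Each term is restricted to the domain of $y$. The norm is defined for bounded measurable functions that are continuous off $V+\tau$ and $C^1$ on $V$.

Call such a function *admissible* if it is also $10$-Lipschitz. If $y$ is a difference of admissible functions and $\|y\|\le1$, then $\sup|y|\le C\|y\|^{1/2}$.

Let $x^0$ be as in Proposition 7, and put $\phi^0=\iota(\Psi(d))$ and $t_0=1-\Theta$. For $\phi$ on $I$, let $\mathcal S_{\beta,n}\phi$ be the function on $\hat I$ which equals $\phi(\cdot+\Theta)$ up to time $t_0$ and solves (1) afterwards. We allow $n=\infty$.

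**Lemma 8.** As $(\beta,n)\to(2,\infty)$, we have $\|\mathcal S_{\beta,n}\phi^0-x^0\|\to0$ uniformly. There is also a uniformly bounded linear operator, independent of $(\beta,n)$, with the following property. For every $\eta>0$ there are a uniform radius and a uniform neighbourhood of $(2,\infty)$ such that $\mathcal S_{\beta,n}$ is $\eta$-close to this operator on the admissible functions within that radius of $\phi^0$.

**Proof.** For $x$ on $\hat I$, let $\mathcal Tx=x$ for $t\le t_0$, and

$$\mathcal Tx(t)=e^{t_0-t}x(t_0)+\int_{t_0-\tau}^{t-\tau}e^{s+\tau-t}f(x(s))\,ds\qquad(t>t_0).$$

Near $x^0$ this map preserves admissibility. Extend $\phi(\cdot+\Theta)$ beyond $t_0$ by $x^0+\phi(1)-\phi^0(1)$. By (15) the extension is a bounded affine map. Since $\Theta\le L\tau$, applying $\mathcal T^L$ to the extension gives $\mathcal S_{\beta,n}\phi$. The number $L$ is fixed, so it suffices to prove both assertions for $\mathcal T$ at $x^0$.

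Let $Z=\{x^0=1\}$. By property 1 of Proposition 7, the points of $Z$ are uniformly separated, lie uniformly inside $V$, and satisfy $|\dot x^0|\ge\delta$. Moreover $|x^0(s)-1|\ge c_*\min(1,\operatorname{dist}(s,Z))$ for a uniform $c_*>0$. Fix a small $\eta_1$, and let $Z_1\subset V$ be the $\eta_1$-neighbourhood of $Z$.

The function $f(x^0)$ is bounded, and tends uniformly to $2x^0\mathbf 1[x^0<1]$ off $Z_1$. The set $V-\tau$ misses $Z_1$. Since $\eta_1$ is arbitrary, $\|\mathcal Tx^0-x^0\|\to0$.

Define $\mathcal Ly=y$ for $t\le t_0$. For $t>t_0$ put

$$\mathcal Ly(t)=e^{t_0-t}y(t_0)+2\int_{t_0-\tau}^{t-\tau}e^{s+\tau-t}\mathbf 1[x^0<1]\,y\,ds-2\sum_{t_*\in Z\cap[t_0-\tau,\,t-\tau]}e^{t_*+\tau-t}\frac{y(t_*)}{|\dot x^0(t_*)|}.$$

The exponential kernel, the separation of $Z$, and (15) show that $\mathcal L$ is uniformly bounded.

Write $1/(1+x^n)=\int\mathbf 1[x<b]\,d\mathsf P_n(b)$. The probability measures $\mathsf P_n$ concentrate at $b=1$, and their densities tend to zero uniformly away from $1$. The measure $\mathsf P_\infty$ is the point mass at $1$. For admissible $x,\tilde x$ and $y=x-\tilde x$,

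$$f(x)-f(\tilde x)=\beta y\int\mathbf 1[x<b]\,d\mathsf P_n+\beta\tilde x\int\big(\mathbf 1[x<b]-\mathbf 1[\tilde x<b]\big)\,d\mathsf P_n .\tag{16}$$

Take $x,\tilde x$ close enough to $x^0$, and $(\beta,n)$ close enough to $(2,\infty)$, in terms of $\eta_1$. Off $Z_1$, the expression (16) is then $(2\cdot\mathbf 1[x^0<1]+O(\eta_1))\,y$.

Consider the component of $Z_1$ around a point $t_*\in Z$. The first term of (16) has integral $O(\eta_1\|y\|)$ there. So does the part of the second term with $|b-1|>c_*\eta_1/2$.

For each remaining $b$, both $x$ and $\tilde x$ cross the level $b$ exactly once in the component, with slope $\dot x^0(t_*)+O(\eta_1)$. The difference of the indicators has constant sign and is supported between the two crossings. By the mean value theorem its integral is

$$-y(t_*)/|\dot x^0(t_*)|+O(\eta_1\|y\|).$$

We sum over the components with their exponential weights. This shows that $\mathcal Tx-\mathcal T\tilde x-\mathcal Ly$ is $O(\eta_1\|y\|)$ off $Z_1+\tau$, and is $O(\|y\|)$ on $Z_1+\tau$. The latter set lies in $V+\tau$ and has measure $O(\eta_1)$ in each unit interval. The first two terms of the norm are therefore $O(\eta_1\|y\|)$.

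If $t\in V$, then $t-\tau\notin V\cup(V+\tau)$ by (15). Differentiating the formulas for $\mathcal T$ and $\mathcal L$ gives the same bound for the third term. ∎

Write $\mathcal F_{\beta,n}\phi=(\mathcal S_{\beta,n}\phi)|_I$ and $\mathcal R=\mathrm{id}-\iota\circ\pi$.

**Lemma 9.**

1. For every $\eta>0$, the maps $\iota$ and $\pi$ are $\eta$-close to uniformly bounded linear operators on balls of a uniform radius around $d$ and $\iota(d)$ respectively. These operators do not depend on $\eta$.
2. $\mathcal R\mathcal F_{2,\infty}\phi=0$ for admissible $\phi$ within a uniform distance of $\phi^0$.

**Proof.** Part 1 is clear for $\pi$. Each value $\iota(d)(t)$ is a uniformly Lipschitz function of a bounded number of coordinates of $d$. It is $C^{1,1}$ in these coordinates as long as $t$ avoids the corners $k\tilde T+\tilde\sigma+d_{k-N}$ and $k\tilde T+S_k$. On $V$ it is smooth in $t$ and $d$ jointly, by (3). As $d$ varies in a ball of radius $\rho'$, the corners sweep out a subset of $V+\tau$ of measure $O(\rho')$ in each unit interval. This proves part 1.

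For part 2, let $x=\mathcal S_{2,\infty}\phi$. By Lemma 8 it is close to $x^0$, both uniformly and in $C^1(V)$. In the cells $k\ge-8N$ it therefore has no gaps, and it crosses $1$ once near local time $0$ and once near $U$. Let $d_k$ now denote its downward crossings.

For $k>-7N$, the restrictions of $x$ to the cells satisfy (8) without the gap term. Integrating (8) successively on the four intervals of length about $\sigma$ gives (4) for $k\ge-3N$. It also gives (4) near $U$ for $k\ge-4N$. Continuity of $x$ then gives (5). By uniqueness of the small solution of (5), $x|_I=\iota(\pi x)$. ∎

### 5.2 Concatenating the blocks

Equation (1) cannot in general be solved backward from a given function. We pull back graphs instead. Let $\mathcal W$ be the set of $6$-Lipschitz admissible functions $\chi$ on $I$ with $\|\chi\|\le\rho_1$. A *leaf* is a set

$$\{\iota(\psi(\chi))+\chi:\ \chi\in\mathcal W\},$$

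where $\psi:\mathcal W\to\mathcal D$ is $\Lambda$-Lipschitz.

**Proposition 10.** There are $\Lambda$, $\rho_1$ and a neighbourhood of $(2,\infty)$, all independent of $\tau\ge\tau_0$, such that the following holds for $(\beta,n)$ in this neighbourhood. For every leaf and every $\omega\in\{0,1\}^K$, there is a leaf which $\mathcal F_{\beta,n}$ maps into the given one. For $\phi$ in the new leaf, $x=\mathcal S_{\beta,n}\phi$ satisfies $\delta\le x\le2$ and

$$D(x,t_i)\ge2\delta\ \text{ if }\omega_i=1,\qquad D(x,t_i)\le\delta\ \text{ if }\omega_i=0 .$$

**Proof.** Let $\psi$ define the given leaf. Apply Proposition 7 to $d=\psi(0)$ and $\omega$. Let $C_1\ge1$ be a uniform bound for the Lipschitz constants of $\Psi$, $\pi$ and $\mathcal F_{\beta,n}$ near the base points. Put

$$\Lambda=2C_1(C_1^2+1),\qquad \rho_2=4(C_1^2+1)\rho_1 .$$

Choose $\eta$ with $(1+\Lambda)\eta\le\frac12$ and $(4C_1^2+5)\eta\le\frac12$. For $|d'-d|\le\rho_2$ and $\chi\in\mathcal W$ define

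$$\Phi(d',\chi)=\mathcal F_{\beta,n}\big(\iota(\Psi(d'))+\chi\big).$$

We claim that, for $\rho_1$ small and $(\beta,n)$ close to $(2,\infty)$:

* $\mathcal R\Phi$ is $\eta$-Lipschitz in each variable;
* $d'-\pi\Phi(d',\chi)$ is $\eta$-Lipschitz in $d'$.

Indeed, by Lemmas 8 and 9, the maps $\mathcal R\mathcal F_{\beta,n}$ and $\pi\mathcal F_{\beta,n}$ are arbitrarily close to linear operators that do not depend on $(\beta,n)$. Up to an arbitrarily small Lipschitz error, we may therefore compute their increments at $(\beta,n)=(2,\infty)$. For increments in $d'$ we may also put $\chi=0$. But then $\mathcal R\Phi=0$ by Lemma 9, and $\pi\Phi(d',0)=d'$ by Proposition 7. This proves the claim.

Fix such a $\rho_1$, small enough that also $\rho_2\le\varepsilon^2$ and $C_1\rho_2\le\varepsilon v/300$. By Lemma 8, $\Phi(d,0)\to\iota(d)$ uniformly as $(\beta,n)\to(2,\infty)$. After shrinking the neighbourhood we have

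$$\|\mathcal R\Phi(d',\chi)\|\le\rho_1/2+\eta(\rho_1+\rho_2)\le\rho_1 .$$

Both $\Phi$ and $\iota(\pi\Phi)$ are $3$-Lipschitz functions of $t$, so $\mathcal R\Phi\in\mathcal W$.

The point $\Phi(d',\chi)$ lies on the given leaf whenever $d'$ is a fixed point of

$$\mathcal G_\chi(d')=d'-\pi\Phi(d',\chi)+\psi\big(\mathcal R\Phi(d',\chi)\big).$$

This map is $\frac12$-Lipschitz in $d'$ and $(C_1^2+1)$-Lipschitz in $\chi$. Shrinking the neighbourhood again gives $|\mathcal G_0(d)-d|\le\rho_2/4$. Then $\mathcal G_\chi$ maps the ball $|d'-d|\le\rho_2$ into itself. Its fixed point $d'(\chi)$ is $2(C_1^2+1)$-Lipschitz in $\chi$.

The map $\chi\mapsto\Psi(d'(\chi))$ is therefore $\Lambda$-Lipschitz. Its values have norm at most $\varepsilon v/150+C_1\rho_2\le\varepsilon v/100$. It defines the required leaf.

By Lemma 8, we may choose $\rho_1$ and the neighbourhood so small that also $\sup|x-x^0|\le\delta/4$. The remaining assertions then follow from Proposition 7. ∎

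## 6 Chaos in the Mackey–Glass equation

### 6.1 Symbolic dynamics

**Theorem 11.** There are positive constants $n_0,\tau_0,\beta_0,\delta,c,L$ with the following property. Let $\gamma=1$, $|\beta-2|\le\beta_0$, $n_0\le n<\infty$ and $\tau\ge\tau_0$. Then there are $\Theta\le L\tau$, an integer $K\ge c\tau$, and times $t_1,\dots,t_K\in(-\Theta,-1)$ such that every array $(\omega_{j,i})\in\{0,1\}^{\mathbb Z\times\{1,\dots,K\}}$ is realized by a solution $x:\mathbb R\to[\delta,2]$ of (1), in the sense that

$$e\,x(j\Theta+t_i+1)-x(j\Theta+t_i)\quad\begin{cases}\ge2\delta&\text{if }\omega_{j,i}=1,\\ \le\delta&\text{if }\omega_{j,i}=0.\end{cases}\tag{17}$$

In particular, $\varphi_\Theta$ has a compact invariant set on which it is semiconjugate to the full shift on $2^K$ symbols.

**Proof.** Fix an integer $j_1>0$. Start with the leaf $\psi=0$, and apply Proposition 10 successively to the rows $\omega_{j_1},\omega_{j_1-1},\dots,\omega_{-j_1}$. The solution starting from any point of the last leaf passes through all the others. After a time shift it satisfies (17) for $|j|\le j_1$.

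These solutions are uniformly Lipschitz and take values in $[\delta,2]$. As $j_1\to\infty$, a subsequence converges locally uniformly to a solution on $\mathbb R$ which satisfies (17) for all $j$.

Let $\mathcal K\subset\mathcal A$ be the compact set of segments of solutions $\mathbb R\to[\delta,2]$. These solutions are analytic, so each is determined by any one of its segments. Hence $\varphi_t$ is a flow on $\mathcal K$. The segments $x_0$ of the solutions satisfying (17) for some array form a closed $\varphi_\Theta$-invariant subset of $\mathcal K$. Reading off the array is a continuous map of this subset onto the full shift. ∎

### 6.2 Entropy, dimension and Lyapunov exponents

**Theorem 12.** There is $c>0$ such that for every $n\ge n_0$ there is $C=C(n)$ with the following property. Let $\gamma=1$, $|\beta-2|\le\beta_0$ and $\tau\ge\tau_0$. Then:

1. The topological entropy of (1) on $\mathcal A$ lies in $[c,C]$.
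2. The Hausdorff and upper box dimensions of $\mathcal A$ lie in $[\tau/C,\ C\tau]$.
3. There is an ergodic invariant probability measure $\mu$ on $\mathcal A$, with entropy at least $c$, such that:
   * every set of positive measure has Hausdorff dimension at least $\tau/C$;
   * the number of positive Lyapunov exponents, counted with multiplicity, lies in $[\tau/C,\ C\tau]$;
   * the largest Lyapunov exponent lies in $[1/(C\tau),\ C/\tau]$.

**Proof.** *Upper bounds.* Let $\lambda=\lambda(n)\ge2$ be a bound for $|f'|$. Let $y$ be a difference of two solutions, or a solution of the variational equation. Variation of constants gives

$$|y(t)|\le\lambda\sup|y_0|,\qquad|\dot y(t)|\le2\lambda\sup|y_0|\qquad(0\le t\le\tau).\tag{18}$$

In particular, $\varphi_\tau$ is $\lambda$-Lipschitz for every $\tau$.

Consider the functions on an interval of length $\tau$ that are bounded by $\lambda$ and are $2\lambda$-Lipschitz. Sample them on a grid of mesh $1/(16\lambda)$ and round the values to multiples of $1/4$. This divides them into at most $e^{C\tau}$ classes of diameter at most $1/2$.

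By (18), the image under $\varphi_\tau$ of a set of diameter at most $r$ is therefore a union of at most $e^{C\tau}$ sets of diameter at most $r/2$. The same holds for the derivative $D\varphi_\tau$. Iterating this on $\mathcal A=\varphi_\tau\mathcal A$ shows that the upper box dimension of $\mathcal A$ is at most $C\tau$. It also shows that $h_{\rm top}(\varphi_\tau|_{\mathcal A})\le C\tau$, so the entropy per unit time is at most $C$.

*Entropy.* By Theorem 11, the flow on $\mathcal K$ has entropy at least $K\log2/\Theta$. This is bounded below by a constant $2c>0$ independent of $\tau$, $n$ and $\beta$. Assertion 1 follows. The variational principle gives a measure $\mu_0$ on $\mathcal K$, ergodic for $\varphi_\tau$, with $h_{\mu_0}(\varphi_\tau)\ge c\tau$.

*Dimension.* The ball of radius $r\lambda^{-j}$ is contained in the Bowen ball of length $j$ and radius $r$ for $\varphi_\tau$. By the local entropy formula, the lower pointwise dimension of $\mu_0$ is at least $c\tau/\log\lambda$ almost everywhere. The mass distribution principle gives the same bound for the Hausdorff dimension of any set of positive measure. This completes assertion 2.

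*Exponents.* The map $\varphi_\tau$ is $C^1$ near $\mathcal K$, and its derivatives are compact by (18). They are injective on $\mathcal K$. Indeed, $f'(x(t))$ is analytic in $t$, and it cannot vanish identically because the critical point of $f$ is not an equilibrium for large $n$.

By (18), every exponent is at most $(\log\lambda)/\tau$. By Ruelle's inequality, the positive exponents have sum at least $c$. So there are at least $c\tau/\log\lambda$ of them.

Let $k$ be their number. On the sum of their Oseledets spaces, $D\varphi_\tau^j$ is expanding for large $j$. The image of the unit ball thus contains a $k$-dimensional unit ball. This image is also covered by $e^{C\tau j}$ sets of diameter at most $2^{1-j}$. Comparing $k$-dimensional volumes gives $2^{(j-1)k}\le e^{C\tau j}$ for large $j$, so $k\le C\tau/\log2$. The largest exponent is at least $c/k$, which gives its lower bound.

*Invariance under the flow.* Put $\mu=\tau^{-1}\int_0^\tau(\varphi_t)_*\mu_0\,dt$. This measure is invariant and ergodic for the flow. Each $(\varphi_t)_*\mu_0$ is ergodic for $\varphi_\tau$ and has the same entropy as $\mu_0$. All the estimates above apply to each of these measures, and hence to $\mu$. ∎

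## 7 Outlook and future directions

Three questions remain.

* **The classical exponents.** Our thresholds $n_0$ and $\tau_0$ are not explicit. Reaching $n=9.65$ or $n=10$ will probably require rigorous integration as in [20, 21]. The argument above suggests what to verify: a periodic orbit with a spectral property like (12), and one localized alternative past that shifts its phase.
* **Other rate constants.** The value $\beta=2$ enters through the shape of the orbit in Lemma 1 and the inequalities of Lemma 2. We do not know whether every $\beta>1$ has a grazing orbit with the properties needed.
* **Typical solutions.** Farmer's experiments concern the statistics of typical initial conditions. It is open whether (1) has a physical measure with the scaling of Theorem 12.
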